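\documentclass{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{example}[Theorem]{Example}
\newtheorem{remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathrm U(1)}
\newcommand{\A}{\mathcal A}
\newcommand{\Gc}{\mathcal G}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\trr}{\triangleright}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}
\title{The classification of the lattice phases in (3+1)D defined by finite gauge groups and gauge 2-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
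The higher Kitaev model attaches an exactly solvable Hamiltonian in 3+1 dimensions to each finite crossed module. We determine when two such models lie in the same phase of matter, and we do the same for all Dijkgraaf--Witten models. We prove that the Dijkgraaf--Witten ground states on $\Z^3$ defined by $(G,\omega)$ and $(G',\omega')$, where $\omega\in H^4(G,\U)$, are in the same phase if, and only if, some isomorphism $G\to G'$ pulls $\omega'$ back to $\omega$. The groups are arbitrary finite groups. The conclusion is the same whether phases are defined by finite-depth circuits, by quasi-local evolutions, by local quantum channels in both directions, or modulo invertible states. Each higher Kitaev model is related by an explicit circuit to a Dijkgraaf--Witten model, and this yields a complete invariant of its phase. As a further consequence, the three-dimensional group cohomology states with different classes in $H^4(G,\U)$ lie in different symmetry protected phases.
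\end{abstract}

\section{Introduction}

Two gapped lattice Hamiltonians are in the same phase of matter if one can be deformed into the other without closing the gap. Such a deformation transports the ground state by a quasi-local unitary evolution \cite{HW,BMNS,NSY}. Solvable models built from different topological quantum field theories (TQFTs) are generally expected to lie in different phases. To prove this, one must recover the data defining a model from a ground state to which an unknown evolution has been applied.

In 2+1D there are rigorous tools for doing so. The $S$-matrix of a commuting projector model is a circuit invariant \cite{Haah}. The category of anyon sectors is an invariant of the phase \cite{OgataB}, and it has been computed for all Levin--Wen models \cite{BK}. Symmetry protected states carry an index in $H^3(G,\U)$ \cite{OgataS,Sopenko}.

In 3+1D the basic examples are the Dijkgraaf--Witten models \cite{DW,WWH}, defined by a finite group $G$ and a class $\omega\in H^4(G,\U)$. The case of trivial $\omega$ is the three-dimensional Kitaev model \cite{Kitaev}. Lan, Kong and Wen \cite{LKW} argued that topological orders whose point particles are all bosons correspond bijectively to isomorphism classes of such pairs, and Johnson-Freyd \cite{JF} established this for topological orders defined in terms of higher categories. On the lattice, loop braiding gives physical arguments that separate many models \cite{WL}, and there are circuit invariants such as a version of topological entanglement entropy \cite{KKR}. To our knowledge, however, it has not been proved that $(G,\omega)$ is an invariant of the lattice phase.

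A second family of examples comes from higher gauge theory. Bullivant, Cal\c cada, K\'ad\'ar, Faria Martins and Martin \cite{BCKMM1,BCKMM2} constructed the \emph{higher Kitaev model} of a finite crossed module $\Gc$, a Hamiltonian realisation of Yetter's TQFT \cite{Yetter}. They proved that its ground state degeneracy on $M$ counts the homotopy classes of maps $M\to B_\Gc$. This leaves open which phases the models represent, and whether they differ from those of ordinary gauge theory. At the level of field theory, electric-magnetic duality relates 2-group gauge theories to Dijkgraaf--Witten theories; see \cite{KT,ZLW}, and \cite{Delcamp} for a tensor network treatment.

In this paper we classify both families up to phase. The results are the following.
\begin{itemize}
\item Two Dijkgraaf--Witten ground states on $\Z^3$ are in the same phase if, and only if, their pairs $(G,\omega)$ are isomorphic (Thm.~\ref{main}). Non-isomorphic pairs remain distinct if we allow stacking with invertible states, or conversion in both directions by circuits of local channels of sublinear depth.
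\item Let $\Gc$ have homotopy groups $\pi$ and $A$, and Postnikov class $k\in H^3(\pi,A)$. The isomorphism class of the pair $(\hat A\rtimes\pi,\langle\alpha\cup k\rangle)$, where $\alpha$ is the tautological $\hat A$-valued 1-cocycle, is a complete invariant of the phase of the higher Kitaev model (Thm.~\ref{hkclass}). In particular, some higher Kitaev models are not in the phase of any Kitaev model.
\item The three-dimensional states of Chen, Gu, Liu and Wen \cite{CGLW} with different classes in $H^4(G,\U)$ are not related by any symmetric quasi-local evolution (Cor.~\ref{spt}).
\end{itemize}
Thus the list of \cite{LKW} has no repetitions on the lattice. We do not address whether every gapped ground state with bosonic point particles appears in it, nor models with emergent fermions.

\subsection{Frames, walls and the recovery of the cocycle}

Suppose that two models are in the same phase. Their local operators can then be made to act on a single ground state, with supports that agree at large scales.

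We first compare the states in which the holonomies between finitely many points have been fixed. We call these \emph{frame vectors}. We show that the frame vectors of the two models differ by unitaries localised at the points, and that this forces $G\cong G'$. This is a finite and elementary counterpart of the uniqueness part of Doplicher--Roberts reconstruction \cite{DR}.

Given a fine enough set of frames, either model can be cut open along a sphere by a shallow circuit. We cut along one sphere using the first model and along a concentric sphere using the second. The result is a two-dimensional system on which $G$ acts with anomaly $\omega-\omega'$, and which has a short-range entangled symmetric state. It remains to prove that such an anomaly vanishes.

The principle that anomalies obstruct short-range entanglement goes back, on the lattice, at least to Else and Nayak \cite{EN}. In two dimensions it was proved for strictly local circuits by Kapustin and Xu \cite{KX}. Kawagoe and Shirley \cite{KS} treat invertible states, assuming that their index extends to circuits with tails. We need a version in which all identities hold only approximately. We encode the anomaly in a finite family of domain wall states, in the spirit of the generalised statistics of \cite{KLXHC,XW,YC}. The difficulty is that a closed domain wall is then only an approximately invertible state on a finite circle, and it is not clear that it can be disentangled. (The analogous problem for cellular automata was solved in \cite{RWW}, using Kitaev's theory of approximate $C^*$-algebras.) We avoid this by taking many copies of the system. In a suitable subgroup of the wreath product $G\wr S_N$, all domain walls can be disentangled explicitly, and the Barratt--Priddy--Quillen theorem shows that this subgroup still detects the anomaly.

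\subsubsection*{Overview of the paper}
In Section \ref{prelim} we fix conventions for cocycles, Dijkgraaf--Witten states and phases. In Section \ref{frames} we recover the gauge group and match the frame vectors. Section \ref{families} contains the vanishing theorem for domain wall families, and does not use gauge theory. In Section \ref{walls} we combine these two results to recover the cocycle. In Section \ref{classification} we deduce the classification of Dijkgraaf--Witten models, of higher Kitaev models and of group cohomology states.

\section{Preliminaries on cocycles, gauge theory states and phases}\label{prelim}

\subsection{Group cocycles and colourings of the cube}

Let $G$ be a finite group. Let $C_k(G)=\Z[G]^{\otimes(k+1)}$ be the homogeneous chain complex, with the diagonal left action of $G$. It is exact in positive degrees. Cochains are homomorphisms to the discrete group $\U$, and a class in $H^4(G,\U)$ is represented by an invariant 4-cocycle $\nu$. Put
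\[
\mu(g_0,g_1,g_2,g_3)=\nu(1,g_0,g_1,g_2,g_3).
\]
Then $\mu(\partial x)=\nu(x)$, so $\mu$ is invariant on 3-cycles. Hence for a 2-cycle $y=\partial x$ and $h\in G$ the phase
\begin{equation}\label{chi}
\chi_\nu(h,y)=\mu(hx)/\mu(x)
\end{equation}
does not depend on $x$. Taking $x=1\otimes y$ shows that it is a product of factors, one for each triple occurring in $y$. If $X$ is a chain of ordered simplices and $g$ is a $G$-valued function on their vertices, we write $g(X)\in C_*(G)$ for the image of $X$.

Let $S$ be the boundary of $[-1,1]^3$. Its closed faces $R_w$ are indexed by $w\in V=\{\pm1,\pm2,\pm3\}$, with $R_{-w}$ opposite to $R_w$. Let $\mathsf O$ be the octahedron, whose simplices are the subsets of $V$ containing no opposite pair. A \emph{colouring} is an element $c$ of the group $G^V$. The colouring which is $g$ at $w$ and $1$ elsewhere is denoted $[g]_w$. There is a fundamental cycle $z_0$ of $\mathsf O$ such that
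\[
c(z_0)=(c_1-c_{-1})\otimes(c_2-c_{-2})\otimes(c_3-c_{-3}).
\]

\begin{definition}[Local function]
A function $f\colon G^V\to\U$ is \emph{local} if, for all $w$ and $g$, the ratio $f(c[g]_w)/f(c)$ does not depend on $c_{-w}$.
\end{definition}

\begin{lemma}\label{detect}
If $\chi_\nu(h,c(z_0))=f(hc)/f(c)$ for a local function $f$ and all $h,c$, then $[\nu]=0$.
\end{lemma}
\begin{proof}
For $i=1,2,3$, let $\Delta_if(c)=f(c)/f(c')$, where $c'$ is $c$ with $c_i$ replaced by $c_{-i}$. The operators $\Delta_i$ commute with the action of $G$. They fix the function $c\mapsto\chi_\nu(h,c(z_0))$, since $c'(z_0)=0$. By locality, $\Delta_1\Delta_2\Delta_3f(c)=\tilde f(c(z_0))$, where the 2-cochain $\tilde f(c_1,c_2,c_3)$ is the value of $f$ when $c_{-1}=c_{-2}=c_{-3}=1$. Hence $\chi_\nu(h,y)=\tilde f(hy)/\tilde f(y)$ for all $y\in I^{\otimes3}$, where $I\subset\Z[G]$ is the augmentation ideal.

The modules $\Z[G]\otimes I^{\otimes k}$ form a subcomplex of $C_*(G)$, with $\partial(g\otimes y)=y$, which is again a free resolution of $\Z$. On it, the 3-cochain $x\mapsto\mu(x)/\tilde f(\partial x)$ is invariant by \eqref{chi}, and its coboundary is $\nu$.
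\end{proof}

\subsection{Dijkgraaf--Witten states}\label{dw}

Triangulate $\R^3$ by the tetrahedra $(v,v+e_i,v+e_i+e_j,v+e_1+e_2+e_3)$, where $v\in\Z^3$ and $i\ne j$. We compute on the oriented simplicial 3-sphere $Y$ obtained from a large box by coning off its boundary, the apex being ordered last.

Each edge carries the Hilbert space $\C[G]$. A configuration $a$ is \emph{flat} on a triangle if $a_{01}a_{12}=a_{02}$. The flat configurations on $Y$ are those of the form $dg$, where $(dg)_{uv}=g_u^{-1}g_v$. The function $g\colon Y^0\to G$ is unique up to left multiplication by a constant. Its values are called \emph{spins}. For a 3-dimensional subcomplex $X$, regarded as an oriented chain, put $\Phi_X(g)=\mu(g(X))$. By \eqref{chi},
\begin{equation}\label{shift}
\Phi_X(hg)=\chi_\nu\big(h,g(\partial X)\big)\,\Phi_X(g).
\end{equation}
In particular $\Phi=\Phi_Y$ is invariant. We will often use the following consequence.
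\begin{quote}
$(*)$ If $g$ and $g'$ differ only on a set $K$ of vertices, then $\Phi(g')/\Phi(g)$ involves only tetrahedra meeting $K$, and it is unchanged when $g,g'$ are replaced by $hg,hg'$.
\end{quote}

\begin{definition}[Spin picture; Dijkgraaf--Witten vector]
The map
\[
F\longmapsto |G|^{-1/2}\sum_gF(g)\,\Phi(g)\ket{dg}
\]
is an isometry from the $G$-invariant vectors of $\bigotimes_{v\in Y^0}\C[G]$ onto the span of the flat configurations. We call it the \emph{spin picture}. The Dijkgraaf--Witten vector $\Omega$ is the image of $\bigotimes_v\ket+$, where $\ket+=|G|^{-1/2}\sum_g\ket g$.
\end{definition}

The vector $\Omega$ is the unique ground state of a Hamiltonian made of commuting projectors \cite{WWH}, which we call its \emph{terms}. The term of a triangle imposes flatness. The term of a vertex $v$ imposes flatness on the closed star of $v$, and then sends $\ket{dg}$ to the average of $(\Phi(g')/\Phi(g))\ket{dg'}$ over the $g'$ that agree with $g$ away from $v$.

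By $(*)$, the expectation value in $\Omega$ of an operator supported in a fixed box is an average over the spins in a slightly larger box, and does not depend on $Y$. These expectation values define the \emph{Dijkgraaf--Witten state} $\psi_{G,\nu}$ on the infinite lattice.

\begin{lemma}[Implementing spin operators]\label{implement}
Let $K$ be a set of vertices of the box, and let $N$ be a connected subcomplex containing their closed stars. A $G$-invariant operator $O$ on the spins in $K$ is the restriction to the flat subspace of an operator on the edges of $N$. The latter has the same norm as $O$, and is unitary if $O$ is.
\end{lemma}
\begin{proof}
The restriction of $dg$ to $N$ determines $g|_N$ up to left multiplication. Changing $g$ on $K$ changes only edges of $N$. By $(*)$, the matrix elements $O(g',g)\Phi(g')/\Phi(g)$ therefore define an operator on the span of the configurations on $N$ of the form $dg$. It is a direct sum of copies of $O$, conjugated by diagonal unitaries. Extend it by the scalar $\|O\|$ on the remaining configurations.
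\end{proof}

\subsection{Phases and local factors}\label{phases}

A spin system has a finite-dimensional Hilbert space at each site of $\Z^3$. The variables of a simplex are placed at its first vertex. For $X\subset\R^3$, let $\A(X)$ be the algebra of operators supported in $X$. \emph{Ancillas} are additional spins in a pure product state.

\begin{definition}[Circuit equivalence; phase]
Two states are \emph{circuit equivalent} if, after adding ancillas, they are related by a finite-depth circuit of unitary gates of bounded diameter. They are \emph{in the same phase} if, after adding ancillas, they are related by the finite-time evolution $\alpha$ of a bounded time-dependent interaction that decays faster than every power of the distance.
\end{definition}

This is the relation produced by gapped paths \cite{BMNS,NSY}. The only property of $\alpha$ that we use is the Lieb--Robinson estimate \cite{NSY}. It says that if $a$ is supported on a finite set $X$, then $\alpha^{\pm1}(a)$ is within $|X|\,\epsilon(r)\|a\|$ of an operator supported within distance $r$ of $X$, where $\epsilon(r)$ decays faster than every power. We will in fact work with a much weaker relation. Put $\Lambda=(-5,5)^3$.

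\begin{definition}[Local factor]\label{factor}
Let $\psi,\psi'$ be states of spin systems with algebras $\A,\A'$. We write $\psi'\preceq\psi$ if, for infinitely many $n$, and after adding to $\psi$ ancillas which may depend on $n$, there are unital $*$-homomorphisms $\alpha_n\colon\A'(n\Lambda)\to\A$ such that:
\begin{enumerate}[(i)]
\item whenever $K\subset U\subset\Lambda$, with $K$ compact and $U$ open, the distance from $\alpha_n(a)$ to $\A(nU)$ tends to $0$, uniformly over $a\in\A'(nK)$ with $\|a\|\le1$;
\item the norm of $\psi\circ\alpha_n-\psi'$ on $\A'(n\Lambda)$ tends to $0$.
\end{enumerate}
\end{definition}

\begin{example}\label{exfactor}
We have $\psi'\preceq\psi$ in each of the following cases.
\begin{enumerate}[(a)]
\item $\psi$ is in the same phase as $\psi'$, or as $\psi'\otimes\psi''$ for some $\psi''$. This follows from the Lieb--Robinson estimate.
\item $\psi\otimes\iota$ and $\psi'\otimes\iota'$ are in the same phase and $\iota$ is \emph{invertible}, meaning that some $\iota\otimes\bar\iota$ is in the phase of a product state. Indeed (a) applies, with $\psi''=\iota'\otimes\bar\iota$.
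\item A circuit of local quantum channels of depth $o(n)$ takes $\psi$ to a state whose trace distance from $\psi'$ on $n\Lambda$ is $o(1)$; cf.\ \cite{CPG}. Dilate each channel to a unitary gate, and let $\alpha_n$ be conjugation by the resulting circuit.
\end{enumerate}
\end{example}

\begin{remark}[Asymptotic conventions]\label{conv}
In Sections \ref{frames}--\ref{walls} we fix a non-principal ultrafilter on the set of values of $n$, and take all limits along it. Vectors and operators are bounded sequences indexed by $n$, and an equality means that the norm of the difference tends to $0$. For reduced states we use the trace norm. Bounded sequences of scalars, or of tensors in a space of fixed dimension, are identified with their limits. The number of identities used in each argument does not depend on $n$.

An operator is \emph{supported in} $U\subset\R^3$ if its $n$-th term is supported in $nU$. It is \emph{supported near} a compact set $K$ if, for each neighbourhood $U$ of $K$, it equals an operator supported in $U$. Operators supported near disjoint compact sets commute. A point $p\in\Lambda$ also stands for a sequence of vertices $p_n$ with $p_n/n\to p$.

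Suppose that $\psi_{G',\nu'}\preceq\psi_{G,\nu}$. We take the box defining $Y$ larger than $n\Lambda$. We include the ancillas in $\Omega$, and the projectors onto their states among the terms of the Hamiltonian. By Def.~\ref{factor}, an operator of the primed model supported near $K\subset\Lambda$ gives an operator of the unprimed model supported near $K$, which we denote by the same letter. This preserves products, adjoints and expectation values. In particular,
\begin{equation}\label{transfer}
a\Omega'=b\Omega'\quad\Longrightarrow\quad a\Omega=b\Omega .
\end{equation}
By polar decomposition, unitaries can be represented by exact unitaries supported in any given neighbourhood of $K$.
\end{remark}

\section{Frames and the gauge group}\label{frames}

\subsection{Excitations confined to small cubes}

Let $P\subset\Lambda$ be finite, and let $D_p\subset\Lambda$ be disjoint closed cubes centred at its points. A \emph{tree for} $Q\subset P$ is a connected union of the cubes $D_p$, $p\in Q$, and of polygonal arcs in $\Lambda$ that avoid the other cubes. Since space is three-dimensional, disjoint subsets of $P$ have disjoint trees.

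\begin{definition}[Frame vector]
For $Q\subset P$ and $c\in G^Q$, the \emph{frame vector} $\Omega_c$ is given in the spin picture by $|G|^{-1/2}\sum_{h}\bigotimes_{p\in Q}\ket{hc_p}$, with $\ket+$ at all other vertices. Note that $\Omega_{hc}=\Omega_c$.
\end{definition}

\begin{lemma}\label{structure}
For each large $n$ there are finite-dimensional unitary $G$-modules $M_p$, invariant unit vectors $\Omega_p\in M_p$, and an isometric inclusion of $(\bigotimes_{p\in P}M_p)^G$ in the Hilbert space of the model, such that $\Omega=\bigotimes_p\Omega_p$ and the following hold for all $Q\subset P$.
\begin{enumerate}[(a)]
\item An invariant operator on $\bigotimes_{p\in Q}M_p$ is the restriction of an operator of the same norm supported near any given tree for $Q$. Unitaries are restrictions of unitaries.
\item An operator supported in a compact subset of the interior of $D_p$ restricts to an invariant operator on $M_p$.
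\item Suppose that a vector is fixed by all the terms that miss the cubes of half the size of $D_p$ centred at the points $p\in Q$. Then it lies in $(\bigotimes_{p\in Q}M_p)^G\otimes\bigotimes_{p\notin Q}\Omega_p$.
\item There are orthonormal vectors $\varepsilon^p_g\in M_p$ such that $h\varepsilon^p_g=\varepsilon^p_{hg}$ and, for $c\in G^Q$,
\[
\Omega_c=|G|^{-1/2}\sum_h\bigotimes_{p\in Q}\varepsilon^p_{hc_p}\otimes\bigotimes_{p\notin Q}\Omega_p .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Replace $nD_p$ by the largest lattice cube inside it, still called $D_p$. The complement $Y^\circ$ of the interiors of these cubes is connected and simply connected. In each cube choose a forest joining every interior vertex to the boundary by a unique path. A configuration $a$ which is flat on $Y^\circ$ determines $g\colon Y^0\to G$, up to left multiplication, by requiring $a=dg$ on $Y^\circ$ and on the forests. The function $g$, and the values of $a$ on the remaining interior edges of the cubes, are unconstrained and determine $a$.

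Let $M_p$ be the space of functions of $g|_{D_p}$ and of the remaining edge values in $D_p$, tensored with the ancillas in $D_p$. The group acts by left multiplication on $g$. An invariant vector $F\in\bigotimes_pM_p$ is sent to a fixed multiple of $\sum F\,\Phi(g)\ket a$, with the other ancillas in their product state. Let $\Omega_p$ be the normalised indicator function of the condition $a=dg$ on $D_p$, tensored with the state of the ancillas. Define $\varepsilon^p_g$ in the same way, prescribing in addition the spin at $p$. This gives (d).

Part (a) is proved as Lem.~\ref{implement} was, since the spins on and next to the cubes of $Q$ can be read, up to one left multiplication, from the edges near a tree. An operator as in (b) changes $g$ only at interior vertices of $D_p$, whose stars lie in $D_p$, so (b) follows from $(*)$. In (c), the triangle terms make the configuration flat on $Y^\circ$ and on the cubes $D_p$ with $p\notin Q$. The vertex terms then say that the amplitude divided by $\Phi$ does not depend on the spins outside the cubes of $Q$.
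\end{proof}

From now on we omit the factors $\Omega_p$ from the notation.

\subsection{Matching the frames of two models}

Suppose that $\psi_{G',\nu'}\preceq\psi_{G,\nu}$. By Lem.~\ref{implement}, a frame vector $\Omega'_{c}$ of the primed model has the form $a\Omega'$, with $a$ bounded and supported in a compact subset of $\Lambda$. We also write $\Omega'_c$ for $a\Omega$, which is well defined by \eqref{transfer}.

\begin{Theorem}[Frame matching]\label{matching}
If $\psi_{G',\nu'}\preceq\psi_{G,\nu}$, then $G'$ is a quotient of $G$. Suppose also that $|G|=|G'|$. Then, for any $P$ with $|P|\geq3$ and any cubes $D_p$ as above, there are an isomorphism $\phi\colon G\to G'$ and unitaries $u_p$ supported near $D_p$ such that
\[
\Big(\prod_{p\in P}u_p\Big)\Omega_c=\Omega'_{\phi(c)}\qquad\text{for all }c\in G^P.
\]
\end{Theorem}
\begin{proof}
Put $m=|G'|$. Add points and cubes to $P$ so as to obtain a set $P^+$ of $6|P|+20$ points, and apply Lem.~\ref{structure} to $P^+$.

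\smallskip\noindent\textbf{Step 1: the vectors $t_Q$.}
For $Q\subset P^+$ with $|Q|\geq2$, let $a_Q$ be $m^{|Q|/2}$ times the projector onto the configurations in which the primed spins in $Q$ are all equal. In the primed spin picture, $a_Q\Omega'=\sum_{x\in G'}\ket{x\cdots x}_Q$, with $\ket+$ elsewhere. Put $t_Q=a_Q\Omega$.

By Lem.~\ref{implement}, $a_Q$ can be implemented near any connected graph containing $Q$, and by \eqref{transfer} the vector $t_Q$ does not depend on the graph. Take two such graphs that meet only in $Q$. For each of them, $t_Q$ is fixed by the product of all the terms that miss a small neighbourhood of the graph. Every term occurring in Lem.~\ref{structure}(c) appears in one of these two products. Hence $t_Q\in(\bigotimes_{p\in Q}M_p)^G$.

By Lem.~\ref{structure}(a), $t_Q=b_Q\Omega$, where $b_Q$ implements the operator on $\bigotimes_{p\in Q}M_p$ of rank one that takes $\bigotimes_{p\in Q}\Omega_p$ to $t_Q$. Let $\mathcal Q$ be a family of disjoint sets. Using disjoint trees, we obtain $\prod_{Q\in\mathcal Q}a_Q\Omega=\prod_{Q\in\mathcal Q}b_Q\Omega=\bigotimes_{Q\in\mathcal Q}t_Q$. Inner products of these vectors can be computed in the primed model. Thus, if $\mathcal Q,\mathcal Q'$ are partitions of the same subset of $P^+$ into blocks of size at least two,
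\begin{equation}\label{gram}
\Big\langle\bigotimes_{Q\in\mathcal Q}t_Q,\bigotimes_{Q\in\mathcal Q'}t_Q\Big\rangle=m^{|\mathcal Q\vee\mathcal Q'|},
\end{equation}
where $\mathcal Q\vee\mathcal Q'$ is the finest common coarsening.

\smallskip\noindent\textbf{Step 2: transport to one cube.}
Fix $o\in P^+\setminus P$. We claim that for each $p\ne o$ there is an equivariant contraction $j_p\colon M_p\to M_o$ such that
\begin{equation}\label{transport}
j_p\,t_{Q\cup\{p\}}=t_{Q\cup\{o\}}\qquad\text{for all non-empty }Q\subset P^+\setminus\{o,p\}.
\end{equation}
Choose $r\neq o,p$. The exchange of the primed spins at $o$ and $p$ takes $t_{\{r,p\}}$ to $t_{\{r,o\}}$, and it can be implemented by a unitary supported away from $D_r$. By Lem.~\ref{structure}(a), the two vectors therefore give the same expectation values to all invariant operators on $M_r$. Their reduced states on $M_r$ are invariant, so these agree in trace norm.

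Regard the two vectors as equivariant operators $T\colon\overline{M_r}\to M_p$ and $T'\colon\overline{M_r}\to M_o$, with polar decompositions $T=v|T|$ and $T'=v'|T'|$. Put $j_p=v'v^*$. The Powers--St{\o}rmer inequality \cite{PS} gives
\[
\|j_pT-T'\|_2^2\le\big\||T|-|T'|\big\|_2^2\le\|T^*T-T'^*T'\|_1\longrightarrow0 .
\]
This is \eqref{transport} for $Q=\{r\}$.

For general $Q$, there is a $G'$-invariant unitary on the primed spins in $P^+\setminus\{o,p\}$ which takes $\ket x_r$ to $\ket{x\cdots x}_Q$ for all $x$, the other spins being $\ket+$ on each side. Indeed, both families of vectors span regular representations. This unitary takes $t_{\{r,p\}}$ to $t_{Q\cup\{p\}}$, and $t_{\{r,o\}}$ to $t_{Q\cup\{o\}}$. With disjoint trees, it commutes with the implementation of the operator $\xi\otimes\xi'\mapsto\langle\Omega_o,\xi'\rangle\,\Omega_p\otimes j_p\xi$ on $M_p\otimes M_o$. The claim follows.

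All the $t_Q$ have norm $\sqrt m$, so \eqref{transport} implies that $j_p^*j_p$ fixes $t_Q$ whenever $p\in Q$ and $o\notin Q$. For distinct points $p_1,\dots,p_k\neq o$, where $2\le k\le|P^+|-2$, put
\[
s_k=(j_{p_1}\otimes\dots\otimes j_{p_k})\,t_{\{p_1,\dots,p_k\}}\in M_o^{\otimes k}.
\]
By \eqref{transport}, this does not change if one $p_i$ is replaced by an unused point. Such replacements connect all ordered $k$-tuples. So $s_k$ is a well-defined symmetric tensor, and $t_Q=(\bigotimes_{p\in Q}j_p^*)s_{|Q|}$.

\smallskip\noindent\textbf{Step 3: the form of $s_k$.}
Consider a closed tensor network whose vertices carry tensors $s_k$ or $\bar s_k$, and in which each edge joins an $s$ to an $\bar s$. Labelling its edges by distinct points of $P^+\setminus\{o\}$ turns it into an inner product as in \eqref{gram}. Hence \emph{every connected network has value $m$}. The set $P^+$ is large enough for all the networks used below.

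Let $\rho=s_2s_2^*$, an operator on $M_o$. Cycles give $\Tr\rho=\Tr\rho^2=\Tr\rho^3=m$, so $\Tr\rho(1-\rho)^2=0$. Thus the sum of the eigenvalues that are at most $1/2$ tends to $0$, and the other eigenvalues tend to $1$. It follows that $\rho$ equals the projector onto a subspace $M$ of dimension $m$. If $\rho$ is applied to one leg of $s_k$, then $\|\rho s_k-s_k\|^2=m-2m+m=0$. So $s_k\in M^{\otimes k}$, and we may pass to the limit in a space of fixed dimension.

Now $s_2$ is a symmetric unitary matrix, so it is the identity matrix in some orthonormal basis of $M$. In this basis we can subdivide edges by $s_2$ or $\bar s_2$, which removes the requirement that edges join an $s$ to an $\bar s$. Any two connected networks with the same non-empty set of free legs are then equal, since their difference has squared norm $m-m-m+m=0$.

In particular $s_3$ is real, and its slices are commuting real symmetric matrices. In a common real orthonormal eigenbasis, symmetry gives $s_3=\sum_x\lambda_xe_x^{\otimes3}$. Two copies of $s_3$ joined along two legs equal $s_2$, so $\lambda_x=\pm1$, and we absorb the signs into the $e_x$. (This is the familiar description of special commutative Frobenius algebras by bases; cf.\ \cite{CPV}.) Since $s_k$ equals a tree of copies of $s_3$, we get $s_k=\sum_xe_x^{\otimes k}$. The contraction $j_p^*$ preserves the norm of $s_2$, so the vectors $e^p_x=j_p^*e_x$ are orthonormal. We have proved that
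\begin{equation}\label{ghz}
t_Q=\sum_{x=1}^m\ \bigotimes_{p\in Q}e^p_x\qquad(o\notin Q,\ \ 2\le|Q|\le|P|).
\end{equation}

\smallskip\noindent\textbf{Step 4: the homomorphism.}
Suppose that unitaries $U_p$ on $M_p$, $p\in P$, are such that $\bigotimes_{p\in Q}U_p$ fixes $t_Q$ whenever $Q\subset P$ has two or three elements. The only product vectors in the span of the $e^p_x\otimes e^q_x$ are multiples of these vectors. Applying this to the reduced states of $t_{\{p,q,r\}}$ gives $U_pe^p_x=\lambda^p_xe^p_{\sigma(x)}$, with one permutation $\sigma$ for all $p$. The equations $\lambda^p_x\lambda^q_x\lambda^r_x=1=\lambda^p_x\lambda^q_x$ show that all the phases are $1$.

This applies to the action of each $g\in G$. It also applies to the primed operators $r_p(h)\colon\ket x\mapsto\ket{xh}$ on the spin at $p$, where $h\in G'$. By Lem.~\ref{structure}(b), these act on $M_p$ and commute with $G$. So the index set in \eqref{ghz} carries a left action of $G$ and a commuting right action of $G'$. The latter is free, because $\langle t_{\{p,q\}},r_p(h)t_{\{p,q\}}\rangle=0$ for $h\ne1$. We may therefore identify the index set with $G'$, so that
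\[
r_p(h)e^p_x=e^p_{xh},\qquad g\,e^p_x=e^p_{\phi(g)x},
\]
for some homomorphism $\phi\colon G\to G'$.

\smallskip\noindent\textbf{Step 5: $\phi$ is surjective.}
Fix distinct $p,q\in P$ and a cube $D$ slightly larger than $D_p$. Let $Z$ be the average over $h\in G'$ of the operators that multiply all primed spins in $D$ on the left by $h$. Each of these changes only the edges leaving $D$. By \eqref{shift}, it changes $\Phi'$ by a factor involving only spins next to $\partial D$. Those spins can be read from a connected collar of $\partial D$ once one of them is normalised, and a change of normalisation conjugates $h$. So $Z$ is implemented by a contraction supported near $\partial D$. In the primed spin picture we see that $Z\Omega=Z^*\Omega=\Omega$ and $Zt_{\{p,q\}}=\Omega$.

The vectors $\xi_p=\sum_{x\in\phi(G)}e^p_x$ are $G$-invariant. By Lem.~\ref{structure}(a), $\xi_p\otimes\xi_q=y_py_q\Omega$, with $y_p,y_q$ supported near $D_p,D_q$. These operators commute with $Z^*$, so
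\[
|\phi(G)|=\langle\xi_p\otimes\xi_q,t_{\{p,q\}}\rangle=\langle\xi_p\otimes\xi_q,Zt_{\{p,q\}}\rangle=\langle\xi_p,\Omega_p\rangle\langle\xi_q,\Omega_q\rangle .
\]
As $\|\xi_p\|^2=\|\xi_q\|^2=|\phi(G)|$, the vector $\xi_p$ is a multiple of $\Omega_p$. It is therefore fixed by every $r_p(h)$, which means that $\phi(G)=G'$.

\smallskip\noindent\textbf{Step 6: the unitaries.}
Suppose that $|G|=|G'|$, so that $\phi$ is an isomorphism. The map $\C[G]\to M_p$, $\ket g\mapsto g\,e^p_1$, is equivariant and asymptotically isometric, and we replace it by its polar part. Two equivariant isometries into $M_p$ differ by an equivariant unitary. So there is an invariant unitary $u_p$ on $M_p$ with $u_p\varepsilon^p_g=e^p_{\phi(g)}$, which we implement near $D_p$. Finally,
\[
\Omega'_{\phi(c)}=m^{-1/2}\prod_{p\in P}r_p\big(\phi(c_p)\big)\,t_P=m^{-1/2}\sum_{x\in G'}\bigotimes_{p\in P}e^p_{x\phi(c_p)} .
\]
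Comparison with Lem.~\ref{structure}(d) finishes the proof.
\end{proof}

\section{Domain wall families on the 2-sphere}\label{families}

In this section we consider a sequence of finite spin systems, each spin being placed at a point of the surface $S$, together with a product vector $\ket0$. The number of spins and their dimensions are unrestricted. Equalities are understood as in Rem.~\ref{conv}.

The \emph{range} of a circuit is the sum, over its layers, of the largest diameter of a gate. We use two standard light cone properties of a circuit $Z$ of range $r$. First, the reduced state of its output on a region $D$ is unchanged if we keep only the gates in the backward light cone of $D$, all of which lie within distance $r$ of $D$. Second, the reduced state of $Z\ket0$ on a union of regions at mutual distances greater than $2r$ is a product state.

\begin{definition}[Domain wall family]\label{family}
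Let $\theta$ be an invariant 4-cocycle on $G$. A \emph{domain wall family of range $\delta$ with anomaly $\theta$} is a family of unit vectors $\Psi_c$, $c\in G^V$, with the following properties.
\begin{enumerate}[(W1)]
\item $\Psi_1$ is obtained from $\ket0$ by a circuit of range at most $\delta$.
\item For each $w\in V$ and $g\in G$ there is a circuit $T_{w,g}$ of range at most $\delta$, with gates within distance $\delta$ of $R_w$, such that $T_{w,g}\Psi_c=\lambda_{w,g}(c)\Psi_{c[g]_w}$ for all $c$. The phase $\lambda_{w,g}(c)$ does not depend on $c_{-w}$.
\item $\Psi_{hc}=\chi_\theta(h,c(z_0))\,\Psi_c$ for all $h\in G$ and all $c$.
\end{enumerate}
\end{definition}

We will show that $[\theta]=0$ if $\delta$ is small. Below, ``close to'' means within distance $O(\delta)$. The implied constants depend only on $G$ and on an integer $N$, which will be chosen in terms of $G$. Conjugating by the circuit in (W1), and cancelling the gates outside the relevant light cones, we may and do assume that $\Psi_1=\ket0$. This replaces $\delta$ by $O(\delta)$.

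Properties (W2) and (W3) imply the following.
\begin{quote}
$(**)$ If $c$ and $c'$ agree, up to left multiplication by a constant, on all faces close to a region $D$, then $\Psi_c$ and $\Psi_{c'}$ have the same reduced state on $D$.
\end{quote}

\subsection{Disentangling closed domain walls}

Fix $w\in V$ and put $\rho_g=\Psi_{[g]_w}$. By $(**)$, this vector is $\ket0$ outside a strip close to the square $\partial R_w$.

\begin{lemma}\label{rings}
Suppose that $g_1\cdots g_N\in[G,G]$. After adding a bounded number of copies of $\ket0$, the vector $\rho_{g_1}\otimes\dots\otimes\rho_{g_N}$ is taken to a multiple of $\ket0\otimes\dots\otimes\ket0$ by a circuit of range $O(\delta)$ whose gates are close to $\partial R_w$.
\end{lemma}
\begin{proof}
Let $E$ exchange two copies of the system on the strip. Up to phases, the three factors of $(T_{w,g}\otimes1)E(T_{w,g}\otimes1)^{-1}$ act as follows:
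\[
\rho_g\otimes\rho_h\longmapsto\ket0\otimes\rho_h\longmapsto\rho_h\otimes\ket0\longmapsto\rho_{hg}\otimes\ket0 .
\]
The gates of $T_{w,g}$ outside the light cone of the strip cancel, so this operator is a circuit of the required kind. So is $E$, which takes $\rho_g\otimes\rho_h$ to $\rho_h\otimes\rho_g$. The commutative monoid generated by the symbols $\rho_g$, with unit $\rho_1$ and relations $\rho_g\rho_h=\rho_{hg}$, is the abelianisation $G^{\ab}$. Hence a bounded number of these moves and their inverses takes $(g_1,\dots,g_N,1,\dots,1)$ to $(1,\dots,1)$.
\end{proof}

\subsection{Algebraic topology preliminaries: wreath products}

Let $W_N=G^N\rtimes S_N$. We write its elements as $\gamma=(c^1,\dots,c^N;s)$. Put
\[
\Gamma_N=\{\gamma\in W_N: c^1\cdots c^N\in[G,G]\},\qquad
\hat\theta(\gamma_0,\dots,\gamma_4)=\prod_{i=1}^N\theta(c^i_0,\dots,c^i_4).
\]
Left multiplication in $W_N$ permutes the coordinates $c^i$ and multiplies them on the left. So $\hat\theta$ is an invariant cocycle on $W_N$. By the definition of the transfer, it represents the transfer from $G\times W_{N-1}$ to $W_N$ of the pull-back of $[\theta]$ from the first factor.

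We need two classical facts. Let $Q_0$ be the identity component of $\Omega^\infty\Sigma^\infty(BG_+)$.
\begin{enumerate}[(T1)]
\item The natural maps $BW_N\to Q_0$ assemble into a map $BW_\infty\to Q_0$ which induces isomorphisms in homology with all local coefficient systems on $Q_0$. This is the Barratt--Priddy--Quillen theorem \cite{BP,Segal}, combined with the group completion theorem with local coefficients \cite{RW}.
\item Regard a class $a\in H^k(G,A)$, where $k>0$ and the coefficients are constant, as a map of spectra $\Sigma^\infty(BG_+)\to\Sigma^\infty BG\to\Sigma^kHA$. Then the pull-back of $\Omega^\infty a$ to $BW_N$ is the transfer of $a$ described above \cite{KP}, \cite[Chapter 4]{Adams}.
\end{enumerate}

\begin{lemma}\label{wreath}
If $[\theta]\neq0$, then the restriction of $[\hat\theta]$ to $\Gamma_N$ is non-zero for all large $N$.
\end{lemma}
\begin{proof}
We identify $H^4(-,\U)$ with $\operatorname{Hom}(H_4(-),\U)$. Let $a\in H^1(G,G^{\ab})$ be the abelianisation map, and let $\tilde Q$ be the covering of $Q_0$ classified by $\Omega^\infty a$. By (T2), its pull-back to $BW_\infty$ is $B\Gamma_\infty$. By (T1), $H_4(\tilde Q)=\varinjlim H_4(\Gamma_N)$. Using (T2) again, it suffices to show that $\Omega^\infty\theta$ is non-trivial on $H_4(\tilde Q)$.

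Let $\mathbb F$ be the fibre of the map of spectra $a\colon\Sigma^\infty BG\to\Sigma HG^{\ab}$. Since $a$ is an isomorphism on $\pi_1$, the space $\Omega^\infty\mathbb F$ is simply connected. So its map to $\Omega^\infty\Sigma^\infty BG\subset Q_0$ lifts to $\tilde Q$. On $H_4(\Omega^\infty\mathbb F)$, the class $\Omega^\infty\theta$ is the composite
\[
H_4(\Omega^\infty\mathbb F)\longrightarrow H_4(\mathbb F)\longrightarrow H_4(BG)\xrightarrow{\ \theta\ }\U .
\]
We show that the first two arrows are surjective.

The counit $\Sigma^\infty\Omega^\infty\mathbb F\to\mathbb F$ is split surjective on homotopy groups. By Freudenthal's theorem the splitting is surjective in degrees at most $3$. So the counit is an isomorphism on $\pi_i$ for $i\le3$ and is onto on $\pi_4$. It is therefore onto on $H_4$.

The cokernel of the second arrow is the image of $H_4(BG)\to H_4(\Sigma HG^{\ab})$. Write $G^{\ab}$ as a sum of cyclic groups $A_j$. The component of this map in $H_4(\Sigma HA_j)$ factors through $H_4(BA_j)=0$. So the cokernel vanishes.
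\end{proof}

\subsection{Vanishing of the anomaly}

\begin{Theorem}\label{vanishing}
For each finite group $G$ there is $\delta_G>0$ with the following property. If there is a domain wall family of range $\delta\le\delta_G$ with anomaly $\theta$, then $[\theta]=0$.
\end{Theorem}
\begin{proof}
Since $H^4(G,\U)$ is finite, we can fix $N$ so that Lem.~\ref{wreath} applies to all its non-zero classes. We show that $[\hat\theta]$ vanishes on $\Gamma=\Gamma_N$.

\smallskip\noindent\textbf{Step 1: a family for $\Gamma$.}
A colouring $\gamma\in\Gamma^V$ consists of colourings $c^1,\dots,c^N\in G^V$ and $s\in S_N^V$. Assign each spin to one face that contains it. On $N$ copies of the system, let $\Pi_s$ move copy $i$ to position $s_w(i)$ at each spin assigned to $w$. Put
\[
\hat\Psi_\gamma=\Pi_s^{-1}\big(\Psi_{c^1}\otimes\dots\otimes\Psi_{c^N}\big).
\]
We also include the spare copies of $\ket0$ needed for Lem.~\ref{rings}, and write $\ket0$ for the product vector of the enlarged system. These vectors have the following properties.
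\begin{enumerate}[(i)]
\item Up to a phase, $\hat\Psi_\gamma$ is obtained from $\hat\Psi_1=\ket0$ by a circuit of range $O(\delta)$.
\item If $\gamma'$ differs from $\gamma$ only at $w$, then $\hat\Psi_{\gamma'}=x\hat\Psi_\gamma$ for a unitary $x$ which is supported close to $R_w$ and does not depend on $\gamma_{-w}$.
\item $\hat\Psi_{\beta\gamma}=\chi_{\hat\theta}(\beta,\gamma(z_0))\hat\Psi_\gamma$ for $\beta\in\Gamma$.
\item For $k\in\Gamma$, the vector $\hat\Psi_{[k]_w}$ is taken to a multiple of $\ket0$ by a circuit $Z_{w,k}$ of range $O(\delta)$ with gates close to $\partial R_w$.
\end{enumerate}
Property (i) follows from (W2). For (ii), take $x=\Pi_{s'}^{-1}\big(\bigotimes_i\lambda_{w,g_i}(c^i)^{-1}T_{w,g_i}\big)\Pi_s$ with the appropriate $g_i$; the permutations cancel except close to $R_w$. We check (iii) on all of $W_N$. For $\beta\in G^N$ it follows from (W3). For $\beta\in S_N$ the vector is unchanged, because the permutation of the $\Psi_{c^i}$ is undone by the change in $\Pi_s^{-1}$, and $\chi_{\hat\theta}(\beta,\cdot)=1$. For (iv), the permutation gates in $\hat\Psi_{[k]_w}$ act trivially except close to $\partial R_w$. We undo them there and apply Lem.~\ref{rings}.

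By (ii) and (iii), property $(**)$ holds for $\hat\Psi$. In particular $\hat\Psi_\gamma$ is $\ket0$ except close to the twelve edges of the cube.

\smallskip\noindent\textbf{Step 2: cutting the edges.}
For each edge $e$ of the cube, fix an ordering $(v,w)$ of its two faces. Let $D_e$ be the set of points within distance $1/4$ of the midpoint of $e$. Put $k=\gamma_v^{-1}\gamma_w$, and let $Z_e$ consist of the gates of $Z_{w,k}$ in the backward light cone of $D_e$. By $(**)$, $\hat\Psi_\gamma$ and $\hat\Psi_{[k]_w}$ have the same reduced state within distance $1/2$ of the midpoint. So $Z_e\hat\Psi_\gamma$ is $\ket0$ on $D_e$. The twelve circuits $Z_e$ have disjoint supports. Their product $Z_\gamma$ satisfies $Z_{\beta\gamma}=Z_\gamma$.

The vector $Z_\gamma\hat\Psi_\gamma$ is $\ket0$ outside eight regions $L_\sigma$, one for each corner $\sigma$ of the cube. Here $L_\sigma$ consists of the points close to the three half-edges at $\sigma$ that are not in any $D_e$. For small $\delta$ these regions are at mutual distance at least $1/4$. By (i), the reduced state on their union is a product state. It is also pure, so each factor is pure.

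The factor on $L_\sigma$ is determined by the three adjacent circuits $Z_e$, and by the reduced state of $\hat\Psi_\gamma$ on a region which is close only to the three faces at $\sigma$. By $(**)$, it depends only on the colours of these three faces, up to left multiplication. For each such class of colours, choose a unit vector representing the factor, and denote it $\xi_\sigma(\gamma)$. Put
\[
\tilde\Psi_\gamma=Z_\gamma^{-1}\Big(\ket0\otimes\bigotimes_\sigma\xi_\sigma(\gamma)\Big).
\]
Then $\hat\Psi_\gamma=f(\gamma)\tilde\Psi_\gamma$ for a phase $f(\gamma)$, and $\tilde\Psi_{\beta\gamma}=\tilde\Psi_\gamma$. By (iii),
\begin{equation}\label{cobound}
\chi_{\hat\theta}(\beta,\gamma(z_0))=f(\beta\gamma)/f(\gamma).
\end{equation}

\smallskip\noindent\textbf{Step 3: $f$ is local.}
Let $\gamma'$ differ from $\gamma$ only at $w$. For each of the four corners $\sigma$ of $R_w$, choose a unitary $U_\sigma$ on $L_\sigma$ that takes $\xi_\sigma(\gamma)$ to $\xi_\sigma(\gamma')$ and depends only on these two vectors. Then $\tilde x=Z_{\gamma'}^{-1}(\bigotimes_\sigma U_\sigma)Z_\gamma$ takes $\tilde\Psi_\gamma$ to $\tilde\Psi_{\gamma'}$. The circuits $Z_e$ of the four edges of $R_{-w}$ cancel in $\tilde x$. So $\tilde x$ does not depend on $\gamma_{-w}$, and it is supported at distance at least $1/2$ from $R_{-w}$. With $x$ as in (ii),
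\[
f(\gamma')/f(\gamma)=\langle\hat\Psi_\gamma,\tilde x^*x\,\hat\Psi_\gamma\rangle .
\]
By $(**)$, the right-hand side does not depend on $\gamma_{-w}$. Thus $f$ is local. By \eqref{cobound} and Lem.~\ref{detect}, $[\hat\theta]$ vanishes on $\Gamma$. By the choice of $N$, $[\theta]=0$.
\end{proof}

\section{Walls and the cocycle}\label{walls}

\subsection{Cutting a model along a sphere}

Fix a small $\eta>0$ with $1/\eta$ an integer. Partition $S$ into \emph{cells} by cutting each face into squares of side $\eta$, and assigning each boundary point to one square that contains it. A vertex $v\neq0$ is placed at the point $v/\|v\|_\infty$ of $S$. It thereby belongs to a cell, and so to a face $w(v)\in V$. Ranges of circuits are measured on $S$. The constants in $O(\eta)$ below are absolute.

For $i=1,2,3$, \emph{wall $i$} is the set of vertices with $\|v\|_\infty\in\{in,in+1\}$. Its two sides are the solid cube $X_i^-=\{\|x\|_\infty\le in\}$ and the complement $X_i^+$ in $Y$ of $\{\|x\|_\infty<in+1\}$. Let $P_i$ consist of one point of wall $i$ over the centre of each cell, and put $P=P_1\cup P_2\cup P_3$.

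Fix a wall and one of its sides $X$. Let $b$ be a $G$-valued function on the vertices of $\partial X$, and let $c$ be one on the points of $P$ that belong to other walls and lie in $X$. Define a unit vector on the edges of $X$ by
\[
\ket{b;c}=\mathrm{const}\cdot\sum_g\Phi_X(g)\ket{dg}.
\]
The sum is over the $g\colon X^0\to G$ extending $b$ and $c$, and the positive constant is independent of $b$ and $c$. By \eqref{shift},
\begin{equation}\label{dirichlet}
\ket{hb;hc}=\chi_\nu\big(h,b(\partial X)\big)\ket{b;c}.
\end{equation}
A colouring $b\in G^V$ defines the function $v\mapsto b_{w(v)}$ on $\partial X$, which we also call $b$. In the next lemma, $\Omega_{c,c'}$ is the frame vector with value $1$ on the points of the chosen wall, values $c$ on the side $X$, and values $c'$ on the other side.

\begin{lemma}[Wall operators]\label{wall}
There are unitaries $x_b$, $b\in G^V$, and circuits $C=x_1$ and $T_{w,g}$ of range $O(\eta)$, all supported near the wall, such that for all $b,c,c'$:
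\begin{enumerate}[(a)]
\item $x_b\Omega_{c,c'}=\ket{b;c}\otimes\zeta(c')$, where $\zeta(c')$ does not depend on $b$ or $c$;
\item $T_{w,g}\ket{b;c}=\lambda_{w,g}(b)\ket{b[g]_w;c}$, where the phase does not depend on $b_{-w}$ or $c$.
\end{enumerate}
The circuit $T_{w,g}$ acts on edges of $X$ within $O(\eta)$ of $R_w$. Each circuit has at most one gate for each cell, and the gates in one layer belong to cells at distance at least $\eta$.
\end{lemma}
\begin{proof}
For each cell, take an invariant unitary on the spins of the wall in that cell which sends $\ket x\ket{+\cdots+}$ to $\ket{x\cdots x}$ for all $x$. Here the first spin is the one at the point of $P$. Implement it by Lem.~\ref{implement}, and let $C$ be the product of these gates. Their order does not matter on the flat subspace, so they can be arranged in a bounded number of layers of the stated kind. In $C\Omega_{c,c'}$, all spins on the wall can be taken to be $1$. Then $\Phi$ is a constant multiple of the product of the amplitudes of the two sides, which gives (a) for $b=1$.

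Let $K$ be the set of vertices of $\partial X$ in one cell, and choose $p\in K$. Let $N\subset X$ be a connected subcomplex along the wall, of diameter $O(\eta)$, containing the stars in $X$ of the vertices of $K$. Given $k\in G$ and spins $g$, let $g'$ be obtained by multiplying the spins in $K$ on the right by $k$. Define a unitary gate on the edges of $N$ by
\[
\ket{dg}\longmapsto\frac{\Phi_X(g_p^{-1}g')}{\Phi_X(g_p^{-1}g)}\,\ket{dg'}
=\frac{\chi_\nu\big(g_p^{-1},g'(\partial X)\big)}{\chi_\nu\big(g_p^{-1},g(\partial X)\big)}\cdot\frac{\Phi_X(g')}{\Phi_X(g)}\,\ket{dg'},
\]
and by the identity on configurations that are not of the form $dg$. The first expression shows that the gate is well defined. The equality is \eqref{shift}. The ratio of the $\chi_\nu$ involves only spins on $\partial X$ in or next to $K$. Hence, for every function $b$ on $\partial X$, the gate takes $\ket{b;c}$ to $\ket{b';c}$ times a phase which depends only on the values of $b$ in or next to $K$. Let $T_{w,k}$ be the product of these gates over the cells of the face $w$, arranged in layers as before. This gives (b).

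For $b\ne1$, let $x_b$ be $\big(\prod_wT_{w,b_w}\big)C$ divided by the phase that results from (b). This gives (a).
\end{proof}

\subsection{Rigidity of the cocycle}

\begin{Theorem}\label{rigidity}
Suppose that $\psi_{G',\nu'}\preceq\psi_{G,\nu}$ and $|G|=|G'|$. Then there is an isomorphism $\phi\colon G\to G'$ such that $[\nu]=\phi^*[\nu']$.
\end{Theorem}
\begin{proof}
Choose $\eta$ sufficiently small compared with the constant $\delta_G$ of Thm.~\ref{vanishing}. Apply Thm.~\ref{matching} to $P$, with cubes much smaller than $\eta$. Use $\phi$ to identify $G'$ with $G$, and put $u_i=\prod_{p\in P_i}u_p$. For $h\in G$, write $\Omega_h$ and $\Omega'_h$ for the frame vectors with value $h$ on $P_1$ and value $1$ on $P_2\cup P_3$. Thus $u_1u_2u_3\Omega_h=\Omega'_h$.

We apply Lem.~\ref{wall} three times:
\begin{itemize}
\item to the unprimed model and the side $X_1^+$, obtaining $x_b$, $C_1$ and $T_{w,g}$;
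\item to the primed model and the side $X_2^-$, obtaining $x'_b$, $C'_2$ and $T'_{w,g}$;
\item to the unprimed model and the side $X_3^-$, obtaining $C_3$.
\end{itemize}
The primed circuits have a bounded number of gates, which are well separated within each layer. By Rem.~\ref{conv}, they give circuits of range $O(\eta)$ in the unprimed model. Operators belonging to different walls commute. Put
\[
\Psi_b=C_3\,x_b\,x'_b\,u_2\,\Omega_1\qquad(b\in G^V).
\]
We show that, after a rescaling, these vectors form a domain wall family of range $O(\eta)$ with anomaly $(\nu/\nu')^{\pm1}$. The result then follows from Thm.~\ref{vanishing}.

\smallskip\noindent\textbf{Property (W1).}
Let $\Sigma=X_1^+\cap X_3^-$ be the shell between walls 1 and 3. In $C_1C_3\Omega_1$ the spins on both walls are $1$. So this vector has the form $\Xi\otimes\zeta$, where $\Xi$ is a vector on the edges and ancillas of $\Sigma$. The operators $T_{w,g}$, $x'_b$ and $u_2$ all act within $\Sigma$. Hence every $\Psi_b$ has the same factor $\zeta$, which we discard. What remains is a system of spins placed on $S$, and $\Psi_1=C'_2u_2\Xi$.

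For each cell, consider the spins in that cell lying strictly between walls 1 and 3. Take an invariant unitary on them which sends $\ket x\ket{+\cdots+}$ to $\ket{x\cdots x}$, the first spin being the one at the point of $P_2$. By Lem.~\ref{implement} it is implemented by a gate in $\Sigma$, whose diameter on $S$ is $O(\eta)$. Together these gates make all spins in $\Sigma$ equal. So they take $\Xi$ to a multiple of the product vector in which every edge has the value $1$. This proves (W1).

\smallskip\noindent\textbf{Property (W2).}
By Lem.~\ref{wall} and \eqref{transfer},
\[
T_{w,g}x_b\Omega_1=\lambda_{w,g}(b)\,x_{b[g]_w}\Omega_1,\qquad
T'_{w,g}x'_b\Omega'_1=\lambda'_{w,g}(b)\,x'_{b[g]_w}\Omega'_1 .
\]
The unitaries $u_1$ and $u_3$ commute with the operators of wall 2. So, in any identity involving only those operators, $\Omega'_h$ can be replaced by $u_2\Omega_h$. It follows that the circuits $T_{w,g}T'_{w,g}$ satisfy (W2).

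\smallskip\noindent\textbf{Property (W3).}
The vector $\Omega_h$ is also the frame vector with value $1$ on $P_1$ and value $h^{-1}$ on $P_2\cup P_3$. Hence Lem.~\ref{wall}(a) and \eqref{dirichlet} give
\[
x_{hb}\,\Omega_1=\chi_\nu\big(h,b(\partial X_1^+)\big)\,x_b\,\Omega_h,\qquad
x'_{hb}\,u_2\Omega_h=\chi_{\nu'}\big(h,b(\partial X_2^-)\big)\,x'_b\,u_2\Omega_1 .
\]
Applying the first identity and then the second, we obtain
\begin{equation}\label{total}
\Psi_{hb}=\chi_\nu\big(h,b(z)\big)\,\chi_{\nu'}\big(h,b(z')\big)\,\Psi_b,
\end{equation}
where $z$ and $z'$ are the images of $\partial X_1^+$ and $\partial X_2^-$ under $v\mapsto w(v)$.

Adjacent vertices do not lie on opposite faces, so $v\mapsto w(v)$ defines simplicial maps from these two surfaces to $\mathsf O$. If the vertices of $\mathsf O$ are placed at $\pm e_i$, each point has positive inner product with its image. So both maps are homotopic to radial projection. The two surfaces are oppositely oriented. Hence, in the complex of ordered simplices of $\mathsf O$ (repeated vertices allowed), $z=\pm z_0+\partial y$ and $z'=\mp z_0+\partial y'$.

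Put $f(b)=\mu(b(y))\,\mu'(b(y'))$. This function is local, since none of its factors involves two opposite faces. By \eqref{chi}, the phase in \eqref{total} is $\chi_{\nu/\nu'}(h,b(z_0))^{\pm1}f(hb)/f(b)$. So the vectors $f(b)^{-1}\Psi_b$ satisfy (W3). They still satisfy (W1) and (W2), because $f$ is local.
\end{proof}

\section{The classification of the Hamiltonian models}\label{classification}

\subsection{Dijkgraaf--Witten models}

\begin{Theorem}[Classification of Dijkgraaf--Witten states]\label{main}
Let $\nu$ and $\nu'$ be 4-cocycles on finite groups $G$ and $G'$. The following are equivalent.
\begin{enumerate}[(1)]
\item There is an isomorphism $\phi\colon G\to G'$ with $[\nu]=\phi^*[\nu']$.
\item $\psi_{G,\nu}$ and $\psi_{G',\nu'}$ are circuit equivalent.
\item $\psi_{G,\nu}$ and $\psi_{G',\nu'}$ are in the same phase.
\item $\psi_{G',\nu'}\preceq\psi_{G,\nu}$ and $\psi_{G,\nu}\preceq\psi_{G',\nu'}$.
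\end{enumerate}
\end{Theorem}
\begin{proof}
Assume (1). After relabelling, $G=G'$ and $\nu'(x)=\nu(x)\beta(\partial x)$ for an invariant 3-cochain $\beta$. Then $\Phi'(g)=\Phi(g)\beta(g(Y))$. Since $\beta$ is invariant, its value on a tetrahedron is a function of the edge variables. So the two states differ by a product of diagonal gates, one for each tetrahedron, which gives (2). Clearly (2) implies (3), and (3) implies (4) by Ex.~\ref{exfactor}. If (4) holds, then $|G|=|G'|$ by Thm.~\ref{matching}, and (1) follows from Thm.~\ref{rigidity}.
\end{proof}

\begin{remark}
By Ex.~\ref{exfactor}, two further relations lie between (2) and (4), and so are also equivalent to (1). One is equality of phases modulo invertible states. The other is convertibility in both directions by circuits of local channels of sublinear depth, with vanishing error.
\end{remark}

\subsection{Higher Kitaev models}

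Let $\Gc=(\partial\colon E\to H,\trr)$ be a finite crossed module. A 2-gauge configuration assigns $h_{01}\in H$ to each edge and $e_{012}\in E$ to each triangle. It is \emph{2-flat} \cite{BCKMM2} if, on all triangles and tetrahedra,
\begin{equation}\label{twoflat}
\partial e_{012}=h_{01}h_{12}h_{02}^{-1},\qquad e_{012}\,e_{023}=(h_{01}\trr e_{123})\,e_{013}.
\end{equation}
The first equation is fake-flatness. In \cite{BCKMM2} it is built into the Hilbert space. In order to compare different models, we regard that space as a subspace of the tensor product of a copy of $\C[H]$ for each edge and a copy of $\C[E]$ for each triangle.

All maps from the 3-sphere to $B_\Gc$ are homotopic. So, by \cite[\S5.2]{BCKMM2}, the higher Kitaev model on $Y$ has a unique ground state, the uniform superposition of the 2-flat configurations. Let $\psi_\Gc$ be its infinite volume limit, whose existence follows from the proof of Thm.~\ref{duality}.

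Put $\pi=H/\partial E$ and $A=\ker\partial$. The group $A$ is central in $E$ and is a $\pi$-module, as is its character group $\hat A$. Choose set-theoretic sections $s\colon\pi\to H$ and $t\colon\partial E\to E$, and put $m(x,y)=t\big(s(x)s(y)s(xy)^{-1}\big)$. The Postnikov class of $\Gc$ \cite{MW} is represented by the $A$-valued 3-cocycle
\[
k(x,y,z)=\big(s(x)\trr m(y,z)\big)\,m(x,yz)\,\big(m(x,y)\,m(xy,z)\big)^{-1}.
\]
Let $\kappa(p_0,\dots,p_3)=p_0\,k(p_0^{-1}p_1,p_1^{-1}p_2,p_2^{-1}p_3)$ be its homogeneous form.

\begin{definition}[Dual pair of a crossed module]
The \emph{dual pair} of $\Gc$ consists of the group $G_\Gc=\hat A\rtimes\pi$ and the class of
\[
\nu_\Gc\big((\alpha_0,p_0),\dots,(\alpha_4,p_4)\big)=\big\langle\alpha_1-\alpha_0,\ \kappa(p_1,p_2,p_3,p_4)\big\rangle .
\]
This is a cup product of equivariant cocycles, so it is an invariant cocycle.
\end{definition}

The next result realises electric-magnetic duality \cite{KT,Delcamp} by a circuit.

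\begin{Theorem}\label{duality}
The states $\psi_\Gc$ and $\psi_{G_\Gc,\nu_\Gc}$ are circuit equivalent.
\end{Theorem}
\begin{proof}
We work on $Y$. Each operation below is a product of commuting gates, which inside the box have bounded diameter and do not depend on $Y$. It therefore defines a finite-depth circuit in infinite volume.

\smallskip\noindent\textbf{Step 1: removing $\partial E$.}
On each edge write $h=y\,s(x)$, with $y\in\partial E$ and $x\in\pi$. Put $\epsilon=t(y)^{-1}$. The edge gauge transformation \cite{BCKMM2}
\[
h_{01}\mapsto\partial(\epsilon_{01})h_{01},\qquad e_{012}\mapsto\epsilon_{01}(h_{01}\trr\epsilon_{12})\,e_{012}\,\epsilon_{02}^{-1}
\]
preserves \eqref{twoflat} and turns $h$ into $s(x)$. Write the transformed triangle variable as $b_{012}^{-1}m(x_{01},x_{12})$. The passage from $e_{012}$ to $b_{012}$ is a permutation of $E$ controlled by the three edges. In the new variables, \eqref{twoflat} says that $x$ is flat, that $b$ takes values in $A$, and that, in additive notation,
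\[
x_{01}b_{123}-b_{023}+b_{013}-b_{012}=k(x_{01},x_{12},x_{23}).
\]
The variables $y$ are unconstrained, so they have become ancillas.

\smallskip\noindent\textbf{Step 2: Fourier transform.}
Write $x=dp$, and put $\tilde b_{012}=p_0b_{012}$. The constraint says that the ordinary coboundary of $\tilde b$ is the 3-cochain $\tau\mapsto\kappa(p_\tau)$. Since $H^2(Y,A)=0$, the solutions form one coset of the group of coboundaries. One solution is $\tilde b_{012}=\kappa(1,p_0,p_1,p_2)$.

Apply the Fourier transform $\C[A]\to\C[\hat A]$ on each triangle. It commutes with $\pi$. The sum over the coset becomes a sum over the $\hat A$-valued 2-cycles, each weighted by its pairing with a solution. Every 2-cycle is the boundary of a 3-chain $\sum_\tau\pm\alpha_\tau\,\tau$, where the signs are the orientations of the tetrahedra. So, up to a constant independent of $p$, the state is a sum over $p$ and $(\alpha_\tau)$ with amplitude
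\[
\prod_\tau\langle\alpha_\tau,\kappa(p_\tau)\rangle^{\pm1}.
\]
The edges carry $dp$. The triangle between $\tau$ and $\tau'$ carries $\pm p_0^{-1}(\alpha_\tau-\alpha_{\tau'})$, where $0$ is its first vertex.

\smallskip\noindent\textbf{Step 3: from tetrahedra to vertices.}
For each vertex $v$, choose a tetrahedron $\tau(v)$ containing it, and add an ancilla in the uniform superposition over $\hat A$. Define $\alpha_v$ by writing the value of this ancilla as $p_v^{-1}(\alpha_v-\alpha_{\tau(v)})$. Consider the new variables
\[
p_u^{-1}(\alpha_v-\alpha_u)\ \text{ on each edge }uv,\qquad p_{\tau_0}^{-1}(\alpha_\tau-\alpha_{\tau_0})\ \text{ on each tetrahedron }\tau,
\]
where $\tau_0$ is the first vertex of $\tau$. The tetrahedra around a vertex are connected through triangles. Hence each new variable is a function of nearby values of $x$, of the triangle variables and of the vertex variables. Conversely, each triangle or vertex variable is a function of nearby values of $x$ and of the new variables. So controlled additions write the new variables into fresh ancillas and then erase the old ones.

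Now apply the phases $\langle\alpha_{\tau_0}-\alpha_\tau,\kappa(p_\tau)\rangle^{\pm1}$, each of which is a function of the variables on $\tau$. The amplitude becomes $\prod_\tau\langle\alpha_{\tau_0},\kappa(p_\tau)\rangle^{\pm1}$, and the tetrahedron variables become ancillas. With $g_v=(\alpha_v,p_v)\in G_\Gc$, the edges carry $dg$, and the amplitude is $\Phi(g)$ for the cocycle $\nu_\Gc$.
\end{proof}

Combining Thms.~\ref{main} and \ref{duality} gives the classification.

\begin{Theorem}[Classification of higher Kitaev models]\label{hkclass}
The higher Kitaev states of two finite crossed modules are in the same phase if, and only if, their dual pairs are isomorphic. In that case they are circuit equivalent. The state $\psi_\Gc$ is in the phase of $\psi_{G,\nu}$ if, and only if, its dual pair is isomorphic to $(G,[\nu])$. \qed
\end{Theorem}

\subsection{Comparison with the Kitaev model}

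The three-dimensional Kitaev model of $G$ has ground state $\psi_{G,1}$. By Thm.~\ref{hkclass}, $\psi_\Gc$ is in the phase of some Kitaev model exactly when $[\nu_\Gc]=0$.

\begin{example}[Different 2-types with the same phase]
Let $\Gc=(\Z_3\to\Z_2)$, with trivial boundary map and $\Z_2$ acting by inversion. Here $k=0$ and $G_\Gc=S_3$. So $\Gc$ defines the same phase as $(\{1\}\to S_3)$, although their classifying spaces have different homotopy groups.
\end{example}

\begin{example}[A phase that contains no Kitaev model]
Let $\Gc=(\partial\colon\Z_4\to\Z_4)$, where $\partial$ is multiplication by $2$ and the generator acts by inversion. Then $\pi=A=\Z_2$. With $s(1)=t(2)=1$ and $s(0)=t(0)=0$, the only non-zero value of $k$ is $k(1,1,1)$. The dual pair is $\Z_2\times\Z_2$ with the class $(-1)^{a\cup b^3}$, where $a,b$ are the two projections. This class evaluates to $-1$ on $S^1\times\mathbb{RP}^3$. Hence $\psi_\Gc$ is not in the phase of the Kitaev model of any finite group.
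\end{example}

In the other direction, if $G$ has no non-trivial abelian normal subgroup and $[\nu]\neq0$, then the phase of $\psi_{G,\nu}$ contains no higher Kitaev model.

\subsection{Symmetry protected phases}

Put a spin $\C[G]$ at each vertex, with $G$ acting by left multiplication. Let $\mathcal D_\nu$ be the diagonal circuit that multiplies by $\Phi(g)$. The group cohomology state of \cite{CGLW} is $\sigma_\nu=\mathcal D_\nu\bigotimes_v\ket+$. Two such states are \emph{in the same symmetry protected phase} if they are related by the evolution of an interaction as in \S\ref{phases} with $G$-invariant terms. We allow ancillas that carry representations of $G$ and are in invariant vectors.

\begin{corollary}\label{spt}
If $\sigma_\nu$ and $\sigma_{\nu'}$ are in the same symmetry protected phase, then $[\nu]=[\nu']$.
\end{corollary}
\begin{proof}
By $(*)$, conjugation by $\mathcal D_{\nu'}$ takes invariant local operators to invariant local operators, and enlarges supports by at most one step. So we can replace $(\nu,\nu')$ by $(\nu/\nu',1)$. We may also assume that the terms of the interaction are supported on boxes.

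We now gauge the symmetry, following the idea of \cite{LG}. Acting by $g_v^{-1}$ on the ancilla at $v$, and passing from $g$ to $dg$, identifies the invariant vectors with the flat subspace tensored with the ancillas. As in Lem.~\ref{implement}, with $\Phi=1$, each term of the interaction becomes a self-adjoint operator of the same norm on a slightly larger box, which preserves the flat subspace. Conversely, the compression of a local operator to the flat subspace is an invariant local operator on the spins and ancillas. Compression intertwines the evolutions of every finite part of the two interactions, and hence their limits. It also pulls $\sigma_\theta$ back to $\psi_{G,\theta}$, for every cocycle $\theta$.

Thus $\psi_{G,\nu/\nu'}$ and $\psi_{G,1}$ are in the same phase. By Thm.~\ref{main}, $[\nu/\nu']=0$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Adams} J.~F. Adams. \emph{Infinite Loop Spaces}. Ann. of Math. Studies 90, Princeton, 1978.

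\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele and R.~Sims. Automorphic equivalence within gapped phases of quantum lattice systems. \emph{Commun. Math. Phys.} 309 (2012), 835--871.

\bibitem{BP} M.~Barratt and S.~Priddy. On the homology of non-connected monoids and their associated groups. \emph{Comment. Math. Helv.} 47 (1972), 1--14.

\bibitem{BK} A.~Bols and B.~Kj{\ae}r. Sector theory of Levin--Wen models I, II. arXiv:2511.21521 and arXiv:2603.01936.

\bibitem{BCKMM1} A.~Bullivant, M.~Cal\c cada, Z.~K\'ad\'ar, P.~Martin and J.~Faria Martins. Topological phases from higher gauge symmetry in 3+1D. arXiv:1606.06639.

\bibitem{BCKMM2} A.~Bullivant, M.~Cal\c cada, Z.~K\'ad\'ar, J.~Faria Martins and P.~Martin. Higher lattices, discrete two-dimensional holonomy and topological phases in (3+1)D with higher gauge symmetry. arXiv:1702.00868.

\bibitem{CGLW} X.~Chen, Z.-C. Gu, Z.-X. Liu and X.-G. Wen. Symmetry protected topological orders and the group cohomology of their symmetry group. \emph{Phys. Rev. B} 87 (2013), 155114.

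\bibitem{CPV} B.~Coecke, D.~Pavlovic and J.~Vicary. A new description of orthogonal bases. \emph{Math. Structures Comput. Sci.} 23 (2013), 555--567.

\bibitem{CPG} A.~Coser and D.~P\'erez-Garc\'{\i}a. Classification of phases for mixed states via fast dissipative evolution. \emph{Quantum} 3 (2019), 174.

\bibitem{Delcamp} C.~Delcamp. Tensor network approach to electromagnetic duality in (3+1)d topological gauge models. \emph{JHEP} 08 (2022), 149.

\bibitem{DW} R.~Dijkgraaf and E.~Witten. Topological gauge theories and group cohomology. \emph{Commun. Math. Phys.} 129 (1990), 393--429.

\bibitem{DR} S.~Doplicher and J.~E. Roberts. Why there is a field algebra with a compact gauge group describing the superselection structure in particle physics. \emph{Commun. Math. Phys.} 131 (1990), 51--107.

\bibitem{EN} D.~V. Else and C.~Nayak. Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge. \emph{Phys. Rev. B} 90 (2014), 235137.

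\bibitem{Haah} J.~Haah. An invariant of topologically ordered states under local unitary transformations. \emph{Commun. Math. Phys.} 342 (2016), 771--801.

\bibitem{HW} M.~B. Hastings and X.-G. Wen. Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance. \emph{Phys. Rev. B} 72 (2005), 045141.

\bibitem{JF} T.~Johnson-Freyd. On the classification of topological orders. \emph{Commun. Math. Phys.} 393 (2022), 989--1033.

\bibitem{KP} D.~S. Kahn and S.~B. Priddy. Applications of the transfer to stable homotopy theory. \emph{Bull. Amer. Math. Soc.} 78 (1972), 981--987.

\bibitem{KT} A.~Kapustin and R.~Thorngren. Higher symmetry and gapped phases of gauge theories. arXiv:1309.4721.

\bibitem{KX} A.~Kapustin and S.~Xu. Higher symmetries and anomalies in quantum lattice systems. arXiv:2505.04719.

\bibitem{KS} K.~Kawagoe and W.~Shirley. Anomaly diagnosis via symmetry restriction in two-dimensional lattice systems. arXiv:2507.07430.

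\bibitem{KKR} I.~H. Kim, A.~Kitaev and D.~Ranard. Topological phases and extendible states. arXiv:2611.39255.

\bibitem{Kitaev} A.~Kitaev. Fault-tolerant quantum computation by anyons. \emph{Ann. Phys.} 303 (2003), 2--30.

\bibitem{KLXHC} R.~Kobayashi, Y.~Li, H.~Xue, P.-S. Hsin and Y.-A. Chen. Generalized statistics on lattices. \emph{Phys. Rev. X} 16 (2026), 011010.

\bibitem{LKW} T.~Lan, L.~Kong and X.-G. Wen. Classification of (3+1)D bosonic topological orders: the case when pointlike excitations are all bosons. \emph{Phys. Rev. X} 8 (2018), 021074.

\bibitem{LG} M.~Levin and Z.-C. Gu. Braiding statistics approach to symmetry-protected topological phases. \emph{Phys. Rev. B} 86 (2012), 115109.

\bibitem{MW} S.~Mac Lane and J.~H.~C. Whitehead. On the 3-type of a complex. \emph{Proc. Nat. Acad. Sci. USA} 36 (1950), 41--48.

\bibitem{NSY} B.~Nachtergaele, R.~Sims and A.~Young. Quasi-locality bounds for quantum lattice systems I. \emph{J. Math. Phys.} 60 (2019), 061101.

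\bibitem{OgataS} Y.~Ogata. An $H^3(G,\mathbb T)$-valued index of symmetry-protected topological phases with on-site finite group symmetry for two-dimensional quantum spin systems. \emph{Forum Math. Pi} 9 (2021), e13.

\bibitem{OgataB} Y.~Ogata. A derivation of braided $C^*$-tensor categories from gapped ground states satisfying the approximate Haag duality. \emph{J. Math. Phys.} 63 (2022), 011902.

\bibitem{PS} R.~T. Powers and E.~St{\o}rmer. Free states of the canonical anticommutation relations. \emph{Commun. Math. Phys.} 16 (1970), 1--33.

\bibitem{RWW} D.~Ranard, M.~Walter and F.~Witteveen. Approximate QCAs in one dimension using approximate algebras. arXiv:2603.08702.

\bibitem{RW} O.~Randal-Williams. `Group-completion', local coefficient systems and perfection. \emph{Q. J. Math.} 64 (2013), 795--803.

\bibitem{Segal} G.~Segal. Categories and cohomology theories. \emph{Topology} 13 (1974), 293--312.

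\bibitem{Sopenko} N.~Sopenko. An index for two-dimensional SPT states. \emph{J. Math. Phys.} 62 (2021), 111901.

\bibitem{WWH} Y.~Wan, J.~Wang and H.~He. Twisted gauge theory model of topological phases in three dimensions. \emph{Phys. Rev. B} 92 (2015), 045101.

\bibitem{WL} C.~Wang and M.~Levin. Braiding statistics of loop excitations in three dimensions. \emph{Phys. Rev. Lett.} 113 (2014), 080403.

\bibitem{XW} H.~Xue and X.-G. Wen. Holographic theory of mixed-dimensional statistics and conservation-encoding hopping-operator algebras. arXiv:2607.08583.

\bibitem{YC} C.~Yang and Y.-A. Chen. Higher-group statistics on lattices. arXiv:2611.16962.

\bibitem{Yetter} D.~N. Yetter. TQFT's from homotopy 2-types. \emph{J. Knot Theory Ramifications} 2 (1993), 113--123.

\bibitem{ZLW} C.~Zhu, T.~Lan and X.-G. Wen. Topological non-linear $\sigma$-model, higher gauge theory, and a realization of all 3+1D topological orders for boson systems. arXiv:1808.09394.

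\end{thebibliography}
\end{document}
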